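# Energy equality, Liouville theorem and partial regularity for steady compressible Navier–Stokes flows with any γ > 1

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every weak solution of the steady isentropic Navier–Stokes system in three dimensions is renormalized and satisfies the energy equality, for every adiabatic exponent $\gamma>1$. No bound on the density and no energy inequality is assumed. It follows that steady flows of finite mass under a potential force are at rest. It also follows that an unforced flow with finite Dirichlet integral and vacuum at infinity is trivial, with no assumption on rates of decay. Finally, the density of every weak solution is locally bounded outside a closed set of zero $\frac{3-\gamma}{\gamma+1}$-dimensional Hausdorff measure, and this set is empty if $\gamma\ge3$. The main step shows that the square root of the Bernoulli function belongs to $H^1$ after an $L^2$ modification of the pressure.

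## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be open and $\gamma>1$. We study

$$\operatorname{div}(\rho u)=0,\qquad \operatorname{div}(\rho u\otimes u)+\nabla p=\operatorname{div}T+\rho f,\qquad p=\rho^\gamma .\tag{1}$$

A *weak solution* is a distributional solution with

$$\rho\ge0,\qquad u\in H^1_{\rm loc},\qquad T\in L^2_{\rm loc},\qquad \sigma:=p+\rho|u|^2\in L^1_{\rm loc},\qquad \rho f\in L^1_{\rm loc}.$$

The *Navier–Stokes system* is the case

$$T=\mathbb S(\nabla u)=\mu(\nabla u+\nabla u^t)+\lambda(\operatorname{div}u)I,\qquad \mu>0,\quad \nu:=2\mu+\lambda>0 .$$

The Bernoulli function is
$$\mathcal B=\tfrac12|u|^2+\tfrac{\gamma}{\gamma-1}\rho^{\gamma-1}.$$
We write $D_0^{1,q}(\Omega)$ for the completion of $C_c^\infty(\Omega)$ in the norm $\|\nabla\cdot\|_q$. A function $v$ *vanishes at infinity* if $|\{|v|>\varepsilon\}|<\infty$ for every $\varepsilon>0$.

### Previous results

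**Liouville theorems.** Consider smooth unforced solutions on $\mathbb R^3$ with bounded density and finite Dirichlet integral. Chae [4] proved $u=0$ when $u\in L^{3/2}$, and Li and Yu [14] when $u\in L^{9/2}$. Li and Niu [15] gave Lorentz-space conditions. Jiu, Tan and Yan [12] removed the Dirichlet condition and gave criteria involving Besov and Morrey norms of $\rho u$.

Cho, Feireisl and Yang [6] asked when the static state is the only steady *weak* solution under a potential force. For bounded densities with finite mass or energy, they treat arbitrary domains and general pressure laws. For unbounded densities they require $\Omega=\mathbb R^3$ and $\gamma\ge3$, together with global integrability of $\rho$ or extra decay of $u$.

**Energy equality and renormalization.** Weak solutions exist for all $\gamma>1$ [11, 20]. The velocity is an admissible test function if $\sigma\in L^2$, but the known estimates give this only for $\gamma\ge3$ [17, 18]. For $\gamma<3$, which includes the physical range $\gamma\le5/3$, the constructions yield only an energy inequality. To my knowledge, not even this inequality was known for an arbitrary weak solution in this range. The DiPerna–Lions lemma [7] gives renormalization if $\rho\in L^2_{\rm loc}$, which is not known for $\gamma$ near $1$.

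**Regularity.** Lions [17, Chapter 6] proved local boundedness of the density for $\gamma>3$. I know of no partial regularity theorem for smaller $\gamma$.

### New results

**Theorem 1 (local energy equality).** *Let $\gamma>1$ and $f\in L^\infty_{\rm loc}$. Every weak solution of (1) satisfies $\sigma|u|\in L^1_{\rm loc}$ and*

$$\operatorname{div}(\rho\mathcal Bu-T^tu)=\rho f\cdot u-T:\nabla u .\tag{2}$$

*Moreover, for every $\beta\in C^1[0,\infty)$ whose derivative is eventually constant,*

$$\operatorname{div}(\beta(\rho)u)+(\rho\beta'(\rho)-\beta(\rho))\operatorname{div}u=0.\tag{3}$$

Put $d(x)=\min\{\operatorname{dist}(x,\partial\Omega),\,1+|x|\}$.

**Theorem 2 (global energy equality).** *Let $\gamma>1$, and consider a weak solution of (1) with $\nabla u,\ T,\ u/d\in L^2(\Omega)$.*

*(a) If $f=0$ and $\rho$ vanishes at infinity, then $\int_\Omega T:\nabla u=0$.*

*(b) Suppose $f\in L^\infty(\Omega)$ and $\min(\rho,1)\in L^2(\Omega)$. For every $G\in W^{1,\infty}(\Omega)$ with $\rho u\cdot(f-\nabla G)\in L^1(\Omega)$,*
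$$\int_\Omega T:\nabla u=\int_\Omega\rho u\cdot(f-\nabla G).$$

Call $\Omega$ a *Hardy domain* if $\|v/d\|_2\le C\|\nabla v\|_2$ for all $v\in C_c^\infty(\Omega)$. Examples are $\mathbb R^3$, bounded and exterior Lipschitz domains, and convex domains.

**Theorem 3 (Liouville theorem).** *Let $\gamma>1$ and let $\Omega$ be a Hardy domain. Let $(\rho,u)$ be a weak solution of the Navier–Stokes system with $u\in D_0^{1,2}(\Omega)$ and $f=\nabla G$. Then $u=0$ in each of the following cases.*

1. *$G=0$ and $\rho$ vanishes at infinity.*
2. *$G\in W^{1,\infty}(\Omega)$ and $\min(\rho,1)\in L^2(\Omega)$. The latter holds if the mass is finite or $\Omega$ is bounded.*
3. *$\nabla G\in L^\infty(\Omega)$, and the mass and kinetic energy are finite.*
4. *$\rho\in L^m(\Omega)$ and $G\in D_0^{1,q}(\Omega)$, where $m,q<\infty$ and $\frac1m+\frac1q=\frac56$.*

*If $\Omega=\mathbb R^3$ and $G=0$, there is always a constant $\rho_\infty\ge0$ such that $\rho-\rho_\infty$ vanishes at infinity. If $\rho_\infty=0$, then $u=0$ and $\rho=0$.*

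Case 4 contains Theorems 5–7 of [6]. For the isentropic law on Hardy domains, case 2 removes the density bound from their finite-mass theorem with Lipschitz potential.

**Theorem 4 (partial regularity).** *Let $\gamma>1$ and $f\in L^\infty_{\rm loc}$. For every weak solution of the Navier–Stokes system there is a relatively closed set $S\subset\Omega$ such that*
$$\rho\in L^\infty_{\rm loc}(\Omega\setminus S),\qquad u\in W^{1,m}_{\rm loc}(\Omega\setminus S)\quad\text{for all }m<\infty .$$
*If $\gamma<3$, then $\mathcal H^{(3-\gamma)/(\gamma+1)}(S)=0$. If $\gamma\ge3$, then $S=\emptyset$.*

We do not settle the Liouville problem with $\rho_\infty>0$, which is the analogue of Leray's incompressible problem. Nor do we decide whether $S$ can be nonempty.

### The method

With $\alpha=\frac{\gamma-1}{\gamma+1}$, the Navier–Stokes system is invariant under

$$(\rho,u,f)\mapsto(r^{1-\alpha}\rho,\ r^\alpha u,\ r^{1+2\alpha}f)(x+r\,\cdot).\tag{4}$$

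The Dirichlet integral is supercritical at small scales if $\gamma<3$, and at large scales if $\gamma>3$. We therefore do not estimate the convective energy flux by its size. We cancel it by cutting off along level sets of $\mathcal B$.

The difficulty is that $\mathcal B$ need not be weakly differentiable. Proposition 9 constructs $\tilde p\ge0$ with $p-\tilde p\in L^2$ such that the modified Bernoulli function has its square root in $H^1$. Every error in the cutoff argument is then a product of two $L^2$ functions.

Level sets of the Bernoulli function are a known tool for regular incompressible flows [5, 13]. The potential estimates of Section 2 follow [2, 8, 11, 19]. We also use Lions' effective viscous flux [17] and Hajłasz's characterization of Sobolev functions [10]. Theorem 4 is an analogue of the Caffarelli–Kohn–Nirenberg theorem [3], and its proof uses compactness in the manner of Lin [16].

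## 2. Preliminaries

In Sections 2–5 we consider a weak solution of (1) with $f\in L^\infty_{\rm loc}$. Unless indicated otherwise, constants depend only on $\gamma$. Put

$$\kappa=1-1/\gamma,\qquad h(z)=z^\kappa/\kappa,$$

so that $\mathcal B=\frac12|u|^2+h(p)$. Fix $s\in(3/2,2)$ with $6/s\le3+2\kappa$.

We use the following notation.

- $\langle v\rangle_B$ is the mean of $v$ over $B$.
- $M$ is the uncentred maximal operator.
- $v_r=v*k_r$, where $k_r=r^{-3}k(\cdot/r)$ and $k\in C_c^\infty(B_1)$ is a fixed nonnegative radial mollifier.
- $\chi\in C_c^\infty(-2,2)$ satisfies $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$.

For $y,z,\omega\ge0$ we have

$$z^{1/\gamma}|h(z)-h(y)|\le|z-y|/\kappa,\tag{5}$$

$$|z-y|\le A(z^{1/\gamma}\omega+\omega^{1/\kappa})\quad\Longrightarrow\quad|h(z)-h(y)|\le C_A\,\omega.\tag{6}$$

Inequality (5) follows from $|1-t^\kappa|\le|1-t|$. For (6), if $z\le\omega^{1/\kappa}$ then $y,z\le C_A\omega^{1/\kappa}$. Otherwise $\omega^{1/\kappa}\le z^{1/\gamma}\omega$, and (5) applies.

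Since $\rho u$ is divergence free, for every $c\in\mathbb R^3$ and every compactly supported Lipschitz field $\Phi$,

$$\int p\operatorname{div}\Phi+\rho\,((u-c)\otimes u):\nabla\Phi=\int T:\nabla\Phi-\rho f\cdot\Phi .\tag{7}$$

Besides standard elliptic, Sobolev and maximal estimates, we use three published results.

- **Adams' inequality [1].** If $m\ge0$ satisfies $\int_{B_t(y)}m\le At^{6/s-2}$ for all balls, then $\int m|v|^2\le CA\|\nabla v\|_s^2$ for $v\in W^{1,s}(\mathbb R^3)$.
- **Hajłasz's theorem [10].** Let $Q$ be a ball. Suppose $|v(x)-v(y)|\le|x-y|(g(x)+g(y))$ for all $x,y$ in a subset of full measure, with $g\in L^2(Q)$. Then $v\in H^1(Q)$ and $|\nabla v|\le Cg$.
- **Iteration lemma [9, Chapter V].** If $Z\ge0$ is bounded and $Z(R)\le\frac12Z(R')+A(R'-R)^{-N}$ for $5\le R<R'\le8$, then $Z(5)\le C_NA$.

**Lemma 5.** *If $\overline{B_{2\ell}(y)}\subset\Omega$ and $0<t\le\ell\le1$, then*

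$$\frac1t\int_{B_t(y)}\sigma+\int_{B_\ell(y)}\frac{p(x)\,dx}{|x-y|}\le\frac C\ell\Big(\int_{B_{2\ell}(y)}(\sigma+\rho|f|)+\|T\|_{L^s(B_{2\ell}(y))}\Big).$$

*Proof.* Let $\xi(x)=(x-y)/\max(|x-y|,t)$. The matrix $\nabla\xi$ is symmetric and nonnegative, and equals $I/t$ on $B_t(y)$. Also
$$|\xi|\le1,\qquad|\nabla\xi|\le 2/|x-y|,\qquad\operatorname{div}\xi\ge2/\max(|x-y|,t).$$
Use (7) with $c=0$ and $\Phi=\eta\xi$, where $\eta$ is a cutoff for $B_\ell(y)$ in $B_{2\ell}(y)$. The stress term is controlled because $|x|^{-1}\in L^{s'}_{\rm loc}$. This bounds the first term. Letting $t\to0$ bounds the second. ∎

**Lemma 6.** *Let $\overline{B_1}\subset\Omega$ and set*
$$\Sigma=\int_{B_1}(\sigma+\rho|f|)+\|T\|_{L^2(B_1)},\qquad U=\|u\|_{H^1(B_1)},\qquad q_0=\frac{3\gamma}{\gamma+2}>1.$$
*There is $\vartheta_0\in(\frac12,1]$ such that*

$$\int_{B_{1/2}}p|u|^2\le C\Sigma U^2,\qquad\|\rho|u|^2\|_{L^{q_0}(B_{1/2})}\le C\Sigma^{1/\gamma}U^2,$$
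$$\int_{B_{1/2}}\rho|u|^3\le C\Sigma^{1-\vartheta_0}(\Sigma^{1/\gamma}U^2)^{\vartheta_0}U .$$

*Proof.* Let $\mathcal N=(-\Delta)^{-1}$ be the Newtonian potential. Extend $u|_{B_1}$ to a compactly supported function with $H^1$ norm at most $CU$. We may assume $p\not\equiv0$ on $B_{1/2}$.

By Lemma 5, $\varphi=\mathcal N(p1_{B_{1/2}})$ satisfies $0<\varphi\le C\Sigma$. Testing its equation with $v^2/\varphi$, for $v\in C_c^\infty$, gives $\int_{B_{1/2}}pv^2/\varphi\le\int|\nabla v|^2$. The first estimate follows by density. The second follows from $\rho|u|^2=(p|u|^2)^{1/\gamma}|u|^{2\kappa}$ and the Hölder and Sobolev inequalities.

Let $e=\rho|u|^21_{B_{1/2}}$ and $\epsilon=\min(q_0-1,1)$. For $y\in B_{1/2}$, Lemma 5 gives
$$t^{-1}\int_{B_t(y)}e\le C\min\{\Sigma,\ t^2Me(y)\}\le C\Sigma^{1-\epsilon}t^{2\epsilon}Me(y)^\epsilon .$$
Summing over dyadic $t\le1$, we get $\mathcal Ne\le C\Sigma^{1-\epsilon}(Me)^\epsilon$ on $B_{1/2}$. Hence
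$$\|\nabla\mathcal Ne\|_2^2=\int e\,\mathcal Ne\le C\Sigma^{1-\epsilon}\|e\|_{1+\epsilon}^{1+\epsilon}.$$
Since $\int e|u|\le C\|\nabla\mathcal Ne\|_2U$, the third estimate holds with $\vartheta_0=(1+\epsilon)/2$. ∎

System (1) is invariant under dilations if $f$ is multiplied by the dilation factor. Lemma 6 therefore shows that $\sigma|u|\in L^1_{\rm loc}(\Omega)$.

## 3. Estimates at one scale

For $\overline{B_{8r}(x)}\subset\Omega$, define the following functions of $(x,r)$:

$$V=|u_r(x)|,\qquad\delta=r\langle|\nabla u|^s\rangle_{B_{8r}(x)}^{1/s},\qquad\tau=\langle|T|^s\rangle_{B_{8r}(x)}^{1/s},$$
$$\omega=(V+\delta)\delta+r\|f\|_{L^\infty(B_{8r}(x))},\qquad P=p_r(x)+\tau+\omega^{1/\kappa}.$$

The next lemma says that, in the convective term, $\rho$ behaves like the constant $P^{1/\gamma}$.

**Lemma 7.** *Let $w=u-u_r(x)$ and $B=B_{4r}(x)$. Then*

$$\langle p\rangle_B\le CP,\qquad\langle\rho(V+|w|)|w|\rangle_B\le CP^{1/\gamma}\omega,$$
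$$\langle\rho|w|^2\rangle_B\le C(P+P^{1/\gamma}V^2)^{1/\gamma}\delta^2 .$$

*Proof.* We may assume $x=0$ and $r=1$. By Poincaré's inequality, $w|_{B_8}$ has an extension with $\|w\|_{W^{1,s}(\mathbb R^3)}\le C\delta$. Define the finite quantities

$$X(R)=\int_{B_R}\rho(V+|w|)|w|,\qquad Z(R)=P+X(R)+\int_{B_R}p .$$

Fix $4\le R<R'\le8$, and put $\ell=(R'-R)/4$ and $Z=Z(R')$. The estimates below are trivial if $Z=0$, so assume $Z>0$. In this proof, $\lesssim$ means $\le C\ell^{-N}$ for some $N=N(\gamma)$. Note that
$$\int_{B_{R'}}\rho\le CZ^{1/\gamma},\qquad V\delta\le\omega\le Z^\kappa .$$

*Step 1: the quadratic term.* Put $\Sigma=Z+Z^{1/\gamma}V^2$. Then $\int_{B_{R'}}(\sigma+\rho|f|)+\tau\le C\Sigma$. Lemma 5 and Hölder's inequality give

$$\int_{B_t(y)}\rho\lesssim\Sigma^{1/\gamma}t^{1+2\kappa}\qquad(y\in B_{R+2\ell},\ t\le\ell).$$

Since $6/s-2\le1+2\kappa$, the function $\rho1_{B_{R+\ell}}$ satisfies Adams' condition with $A\lesssim\Sigma^{1/\gamma}$. (For $t>\ell$, use its total mass.) Therefore

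$$\int_{B_{R+\ell}}\rho|w|^2\lesssim\Sigma^{1/\gamma}\delta^2\le Z^{1/\gamma}(1+V^2Z^{-\kappa})\delta^2\le Z^{1/\gamma}\omega.\tag{8}$$

*Step 2: the linear term.* We claim that

$$X(R)\lesssim Z^{1/\gamma}\omega.\tag{9}$$

If $V^2\le\omega$, this follows from (8) and Cauchy–Schwarz. Suppose $V^2>\omega$. Rotate coordinates so that the mollified velocity at the origin is $(0,0,V)$, and write points as $(x',z)$.

Take a radial $\eta\in C_c^\infty(B_{R+\ell})$ with $0\le\eta\le1$, $\eta=1$ on $B_R$, and $|\nabla\eta|\le C/\ell$. Define functions of $z$ by

$$m=\int\rho\eta\,dx',\quad n=\int\rho|w|\eta\,dx',\quad e=\int\rho|w|^2\eta\,dx',\quad j=\int\rho(u\cdot e_3)\eta\,dx'.$$

Then $n^2\le me$ and $Vm\le|j|+n$. The continuity equation gives $j'=\int\rho u\cdot\nabla\eta\,dx'$. Hence, by (8),
$$\|j\|_\infty\lesssim Z^{1/\gamma}(V+\omega^{1/2})\le2Z^{1/\gamma}V .$$

On slices where $Vm\le2n$ we have $Vn\le2e$, so (8) controls their contribution to $V\int n\,dz$.

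On the other slices $Vm\le2|j|$, so $m\lesssim Z^{1/\gamma}$. Our choice of $s$ gives $W^{1,s}(\mathbb R^2)\subset L^{3/\kappa}(\mathbb R^2)$. By Hölder's inequality,

$$n(z)\le Cm(z)^{2/3}\,\|\rho\eta(\cdot,z)\|_{L^\gamma(\mathbb R^2)}^{1/3}\,\|w(\cdot,z)\|_{W^{1,s}(\mathbb R^2)} .$$

Integrate over these slices, using Hölder exponents $3$ and $3/2<s$. The result is $\lesssim Z^{1/\gamma}\delta$. Since $V\delta\le\omega$, this proves (9).

*Step 3: the pressure.* With $\eta$ as above, the radial function $\psi=\eta-k\int\eta$ has integral zero. The field
$$\Phi(y)=y|y|^{-3}\int_0^{|y|}\psi(t)t^2\,dt$$
is supported in $B_{R+\ell}$ and satisfies $\operatorname{div}\Phi=\psi$ and $|\Phi|+|\nabla\Phi|\le C$. By (7),
$$\int_{B_R}p\le C\big(P+X(R+\ell)+Z^{1/\gamma}\omega\big).$$
Apply (9) with the radii $R+\ell<R'$, and then Young's inequality:

$$Z(R)\le CP+C\ell^{-N}Z(R')^{1/\gamma}\omega\le\tfrac12Z(R')+C(R'-R)^{-N/\kappa}P .$$

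The iteration lemma gives $Z(5)\le CP$. Now (8) and (9), with $R=4$ and $R'=5$, complete the proof. ∎

**Lemma 8.** *Suppose $\Pi\in L^2$ satisfies $\Delta\Pi=\operatorname{div}\operatorname{div}T$ in $B_{8r}(x)$, and put $F=p-\Pi$. Then*

$$|F_{2r}(x)-F_r(x)|\le CP^{1/\gamma}\omega,\tag{10}$$
$$|p_r(z)-p_r(x)|\le C(P^{1/\gamma}\omega+\tau)\qquad(|z-x|\le r).\tag{11}$$

*Proof.* By Newton's theorem, $\Delta\psi=(k_{2r}-k_r)(\cdot-x)$ has a solution $\psi\in C_c^\infty(B_{2r}(x))$ with $|\nabla\psi|\le Cr^{-2}$ and $|\nabla^2\psi|\le Cr^{-3}$. Use (7) with $\Phi=\nabla\psi$ and $c=u_r(x)$. Since $\int T:\nabla^2\psi=\int\Pi\Delta\psi$, Lemma 7 gives (10).

Taking instead $\Phi=k_r(\cdot-z)e_i$ gives $r|\nabla p_r(z)|\le C(P^{1/\gamma}\omega+\tau)$, which implies (11). ∎

## 4. A Sobolev substitute for the Bernoulli function

Let $Q$ be a ball of radius $R$ such that the closure of $Q^*=20Q$ lies in $\Omega$. Define

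$$a=\|f\|_{L^\infty(Q^*)}^{1/2},\qquad\Pi=\Delta^{-1}\operatorname{div}\operatorname{div}(T1_{Q^*}),\qquad F=p-\Pi,$$
$$g=C_0\Big[M\Big(\big((|\nabla u|+|T|)1_{Q^*}+|\Pi|\big)^s\Big)\Big]^{1/s}.$$

The function $g$ is lower semicontinuous. Since $s<2$,

$$\|Mg\|_2\le C\|g\|_2\le C\big(\|\nabla u\|_{L^2(Q^*)}+\|T\|_{L^2(Q^*)}\big).\tag{12}$$

Choose $C_0\ge1$ so that $\tau(x,r)\le g(x)$ and $|\Pi_r(z)|\le g(x)$ whenever $x\in Q$ and $|z-x|\le r\le2R$.

**Proposition 9.** *There is a measurable $\tilde p\ge0$ on $Q$ such that*
$$b:=\big(a^2+\tfrac12|u|^2+h(\tilde p)\big)^{1/2}\in H^1(Q)$$
*and, almost everywhere,*

$$|p-\tilde p|\le Cg,\qquad|\nabla b|\le C(Mg+a).\tag{13}$$

*There is also $W\in H^1(Q)$ with $W\ge b$ such that, for every $K>0$, almost every $x\in A_K:=\{W\le K\}$, and all $r\le R$,*

$$\langle\rho+\sigma\rangle_{B_r(x)}\le C_K(1+g(x)),\tag{14}$$
$$\big\langle(\rho+\rho(x))\,|u-u(x)|^2\big\rangle_{B_r(x)}\le C_Kr^2(1+g(x))^3 .\tag{15}$$

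*Proof.* Let $Q_0$ be the set of points of $Q$ that are Lebesgue points of $u,\rho,p,\Pi$ and at which $g$ and $Mg$ are finite.

*Step 1: summation over scales.* For $x\in Q_0$ and $r\le2R$, put $r_j=2^{-j}r$ and

$$D(x,r)=\sum_{j\ge0}r_j\inf_{B_{r_j}(x)}(g+a),\qquad\Theta(x,r)=\big(|u(x)|+a+D(x,r)\big)D(x,r).$$

We have $|u_t(x)-u_{t/2}(x)|\le C\delta(x,t)\le Ct\inf_{B_t(x)}g$. Consequently

$$\sup_{j\ge0}|u_{r_j}(x)-u(x)|\le CD(x,r),\qquad\sum_{j\ge0}\omega(x,r_j)\le C\Theta(x,r).\tag{16}$$

Write $\omega_j=\omega(x,r_j)$. Since $p_{r_j}(x)+\tau(x,r_j)\le F_{r_j}(x)+2g(x)$, estimate (10) gives, for $j\ge1$,

$$|F_{r_{j-1}}(x)-F_{r_j}(x)|\le C\big[(F_{r_j}(x)+2g(x))^{1/\gamma}\omega_j+\omega_j^{1/\kappa}\big].$$

Let $C_1\ge2$ be a constant, fixed below. Let $\varphi(z)$ be either $\max(z,g(x))$ or $z+C_1g(x)$. In both cases $\varphi$ is $1$-Lipschitz and $z+2g(x)\le3\varphi(z)$. Apply (6) to consecutive values of $\varphi(F_{r_j}(x))$ and sum over $j$:

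$$\big|h(\varphi(F_r(x)))-h(\varphi(F(x)))\big|\le C\Theta(x,r).\tag{17}$$

*Step 2: a two-point inequality.* On $Q_0$, where $F\ge-g$, define

$$h^+=h(F+C_1g),\qquad h^-=\min\big\{h(\max(F,g)),\ 2h(\max(F,g))-2h(g)\big\}.$$

Then $0\le h^-\le h(F_+)\le h^+$, and $h^-=h(F)$ wherever $F\ge2^{1/\kappa}g$.

Let $x,y\in Q_0$ be distinct and put $r=|x-y|$. The expression defining $h^-$ is a $2$-Lipschitz function of $h(\max(F,g))$. It is at most $h(F_+)$ for every real value of $F$. So (17) gives
$$h^-(x)\le h(F_r(x)_+)+C\Theta(x,r).$$

By (11), centred at $y$, we can fix $C_1=C_1(\gamma)\ge2$ so that
$$F_r(x)\le z+CP(y,r)^{1/\gamma}\omega(y,r),\qquad z:=F_r(y)+C_1g(y).$$
Since $z\ge p_r(y)+\tau(y,r)$, (6) and (17) give
$$h(F_r(x)_+)\le h(z)+C\omega(y,r)\le h^+(y)+C\Theta(y,r).$$
Thus

$$h^-(x)\le h^+(y)+C\big(\Theta(x,r)+\Theta(y,r)\big).\tag{18}$$

Let $L(x,y)$ be the infimum of the line integral of $g+a$ over polygonal paths in $Q$ from $x$ to $y$. Each such path has length at least $r_j/2$ in $B_{r_j}(x)\setminus B_{r_{j+1}}(x)$. Hence $D(x,r)\le2L(x,y)$, and likewise $D(y,r)\le2L(x,y)$. From (16) and $|u_r(x)-u_r(y)|\le C\delta(x,r)$ we also get $|u(x)-u(y)|\le CL(x,y)$.

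Put $b^\pm=(a^2+\frac12|u|^2+h^\pm)^{1/2}$. Then (18) yields
$$b^-(x)^2\le b^+(y)^2+C\big(b^+(y)+L(x,y)\big)L(x,y).$$
Therefore, for some $C_2=C_2(\gamma)$,

$$b^-(x)\le b^+(y)+C_2L(x,y)\qquad(x,y\in Q_0).\tag{19}$$

*Step 3: construction of $b$.* Define
$$b(x)=\inf_{y\in Q_0}\{b^+(y)+C_2L(x,y)\}.$$
By (19) and the triangle inequality for $L$, on $Q_0$ we have
$$b^-\le b\le b^+,\qquad|b(x)-b(y)|\le C_2L(x,y).$$

To bound $L$ from above, average over the paths $[x,z]\cup[z,y]$ with $z\in Q\cap B_r(x)$, where $r=|x-y|$. This set has measure at least $r^3/C$, so

$$L(x,y)\le C\int_{B_r(x)}\frac{g(z)+a}{|x-z|^2}\,dz+C\int_{B_{2r}(y)}\frac{g(z)+a}{|y-z|^2}\,dz\le Cr\big(Mg(x)+Mg(y)+a\big).$$

Thus $b$ is Lipschitz on each set $Q_0\cap\{Mg\le n\}$, and hence measurable. By Hajłasz's theorem, $b\in H^1(Q)$ and $|\nabla b|\le C(Mg+a)$.

Define $\tilde p$ by $h(\tilde p)=b^2-a^2-\frac12|u|^2$, so that $h^-\le h(\tilde p)\le h^+$. Where $F\ge2^{1/\kappa}g$, we have $F\le\tilde p\le F+C_1g$. Elsewhere both $p$ and $\tilde p$ lie in $[0,Cg]$. Since $|p-F|\le g$, (13) follows.

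*Step 4: the sets $A_K$.* Let
$$W(x)=b(x)+\int_{Q^*}\frac{g(z)+a}{|x-z|^2}\,dz .$$
The integral is a first-order Riesz potential of an $L^2$ function, so $W\in H^1(Q)$. Also $D(x,r)\le CW(x)$.

For $x\in A_K\cap Q_0$, it follows that $V+\delta\le CK$ and $\omega+\Theta\le CK^2$. By (17) and (13),
$$h(p_r(x))\le h^+(x)+CK^2\le C\big(K^2+h(g(x))\big).$$
Hence $P(x,r)\le C_K(1+g(x))$, and Lemma 7 gives (14). In particular $\rho(x)\le C_K(1+g(x))$.

Finally, $\delta+|u_r(x)-u(x)|\le Crg(x)$, and the Sobolev–Poincaré inequality gives $\langle|u-u_r(x)|^2\rangle_{B_r(x)}\le C\delta^2$. Together with the last estimate of Lemma 7, these prove (15). ∎

## 5. Proof of Theorem 1

We keep the notation of Section 4. Let $\mathcal T$ be the set of $\theta\in H^1(Q)\cap L^\infty(Q)$ that have compact support in $Q$ and vanish a.e. outside some $A_K$. Then $\nabla\theta$ also vanishes a.e. outside $A_K$.

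The class $\mathcal T$ is stable under multiplication by $H^1$ functions that are bounded on each $A_K$, such as $b$ and the components of $u$. For $\phi\in C_c^\infty(Q)$,

$$\phi_K:=\phi\,\chi(W/K)\in\mathcal T,\qquad\phi_K\to\phi\ \text{ in }H^1\text{ and boundedly a.e.}\tag{20}$$

*Step 1: testing the equations.* Both equations in (1) may be tested with elements of $\mathcal T$. Indeed, mollify the equations and test them. By (14), the mollifications of $\rho u$, $\rho u\otimes u$ and $p$ are bounded on $A_K$ by $C_K(1+g)\in L^2$. So dominated convergence applies as $r\to0$. The remaining terms converge because $T\in L^2_{\rm loc}$ and $\rho f\in L^1_{\rm loc}$.

*Step 2: renormalization.* The continuity equation gives $\operatorname{div}(\rho_ru)=\mathcal R_r$, where

$$\mathcal R_r(x)=\big[\rho_r\operatorname{div}u-\rho(\operatorname{div}u)_r\big](x)+\int(\rho(y)-\rho(x))\,(u(x)-u(y))\cdot\nabla k_r(x-y)\,dy .$$

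By Cauchy–Schwarz and (15), the integral is bounded on $A_K$ by
$$C_K\langle|\rho-\rho(x)|\rangle_{B_r(x)}^{1/2}(1+g(x))^{3/2}.$$
Thus $\mathcal R_r\to0$ a.e. on $A_K$, and $|\mathcal R_r|\le C_K(1+g)^2$ there. Hence $\mathcal R_r\to0$ in $L^1(A_K)$.

Let $\beta\in C^1[0,\infty)$ be eventually constant. Multiply the equation by $\theta\beta'(\rho_r)$ and let $r\to0$:

$$\int\beta(\rho)u\cdot\nabla\theta=\int\theta\,(\rho\beta'(\rho)-\beta(\rho))\operatorname{div}u\qquad(\theta\in\mathcal T).\tag{21}$$

Taking $\theta=\phi_K$ and letting $K\to\infty$ gives (3) for such $\beta$. Adding a multiple of the continuity equation gives the general case.

Next use (21) with $\beta(z)=\int_0^z\gamma t^{\gamma-1}\chi(t/n)\,dt$ and let $n\to\infty$. Since $p\in L^2(A_K)$ and $u\in L^\infty(A_K)$,

$$\int pu\cdot\nabla\theta=(\gamma-1)\int\theta\,p\operatorname{div}u .\tag{22}$$

Test the momentum equation with $\theta u$ and the continuity equation with $\frac12\theta|u|^2$. Combining these with (22) gives

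$$\int\theta\,(T:\nabla u-\rho f\cdot u)=\int(\rho\mathcal Bu-T^tu)\cdot\nabla\theta\qquad(\theta\in\mathcal T).\tag{23}$$

*Step 3: a renormalized energy identity.* For $G\in W^{1,\infty}(Q)$, put

$$Y=b^2-a^2-G,\qquad J=\rho\,(h(p)-h(\tilde p))\,u-T^tu,\qquad\mathcal E=T:\nabla u-\rho u\cdot(f-\nabla G).$$

Then $\rho\mathcal Bu-T^tu=\rho(Y+G)u+J$. By (5) and (13),

$$\rho|\mathcal B-G-Y|\le Cg,\qquad|J|\le C|u|g,\qquad|\nabla Y|\le Cb(Mg+a)+|\nabla G|.\tag{24}$$

Testing the continuity equation with $\theta(Y+G)$ turns (23) into
$$\int\theta\,\mathcal E=\int J\cdot\nabla\theta-\int\theta\rho u\cdot\nabla Y .$$

Let $\Lambda\in C_c^\infty(\mathbb R)$. On $\{Y\in\operatorname{supp}\Lambda\}$, the functions $b$, $u$, $\tilde p$ and $\rho/(1+g)$ are bounded. Therefore
$$\Lambda(Y),\Lambda'(Y)\in H^1\cap L^\infty,\qquad\rho\Lambda(Y)u+\Lambda'(Y)J\in L^2,\qquad\Lambda''(Y)J\cdot\nabla Y\in L^1 .$$
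Take $\theta=\phi_K\Lambda'(Y)$, and test the continuity equation with $\phi_K\Lambda(Y)$. Letting $K\to\infty$ by (20), we obtain, for all $\phi\in C_c^\infty(Q)$,

$$\int\phi\,\Lambda'(Y)\mathcal E=\int\big(\rho\Lambda(Y)u+\Lambda'(Y)J\big)\cdot\nabla\phi+\int\phi\,\Lambda''(Y)J\cdot\nabla Y.\tag{25}$$

*Step 4: conclusion.* Take $G=0$ and $\Lambda(z)=z\chi(z/t)$ with $t>a^2$. Then
$$|\Lambda(z)|\le|z|,\qquad|\Lambda'|\le C,\qquad|\Lambda''(z)|\le Ct^{-1}1_{\{t\le|z|\le2t\}}.$$
By (24) and $|u|\le\sqrt2\,b$, the last integral in (25) is bounded by
$$C\|\phi\|_\infty\int_{Q\cap\{Y\ge t\}}g\,(Mg+a),$$
which tends to zero as $t\to\infty$. Also $\rho Y|u|\le C(\sigma+g)|u|\in L^1(Q)$ by Lemma 6. Dominated convergence in the other terms gives (2) in $Q$, and hence in $\Omega$. ∎

## 6. Proofs of Theorems 2 and 3

### Proof of Theorem 2

The function $d$ is positive and $1$-Lipschitz on $\Omega$. Whitney's construction gives a locally finite cover by balls $Q_i=B_{d(x_i)/50}(x_i)$ such that the balls $Q_i^*$ have bounded overlap. It also gives a partition of unity $0\le\phi_i\in C_c^\infty(Q_i)$ with $\sum_i|\nabla\phi_i|\le C/d$. Sobolev's inequality for $u\sum_{i\le n}\phi_i$ shows that $u\in L^6(\Omega)$.

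In case (a), set $G=0$. Let $a_i,g_i,b_i,Y_i,J_i$ be the objects constructed on $Q_i$. By (12),
$$\bar g:=\Big(\sum_i1_{Q_i}(Mg_i)^2\Big)^{1/2}\in L^2(\Omega).$$

For large $t$, choose
$$\Lambda(z)=z\big(\chi(z/t)-\chi(tz)\big)\ \text{ in case (a)},\qquad\Lambda(z)=z\chi(z/t)\ \text{ in case (b)}.$$
In both cases $|\Lambda'(z)|+|z\Lambda''(z)|\le C$, uniformly in $t$.

Write the flux in (25) on $Q_i$ as $\Psi+\Xi_i$, where
$$\Psi=\rho\Lambda(\mathcal B-G)u-T^tu,$$
$$\Xi_i=\rho\big(\Lambda(Y_i)-\Lambda(\mathcal B-G)\big)u+\Lambda'(Y_i)J_i+T^tu .$$
By (24), $|\Xi_i|\le C|u|\bar g$, uniformly in $t$ and $i$.

For fixed $t$, we have $\rho\Lambda(\mathcal B-G)\in L^2(\Omega)$. In case (a), this function is bounded and vanishes outside $\{\mathcal B\ge1/t\}$, which has finite measure. In case (b), it is bounded by $C_t\min(\rho,1)$. Hence $\Psi/d\in L^1(\Omega)$, and so $\sum_i\int\Psi\cdot\nabla\phi_i=0$.

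Next we bound the last integrand in (25), uniformly for large $t$.

- In case (a), $a_i=0$ and $Y_i=b_i^2$. So (24) gives $|\Lambda''(Y_i)J_i\cdot\nabla Y_i|\le C\bar g^2$.
- In case (b), allow constants to depend on $\|f\|_\infty$ and $\|G\|_{W^{1,\infty}}$. The set $A=\{|u|+\rho+\bar g\ge1\}$ has finite measure, and $|Y_i|\le C$ outside $A$. Where $\Lambda''(Y_i)\ne0$, we have $t\le Y_i\le2t$ and $b_i^2\le3t$. So $|\Lambda''(Y_i)J_i\cdot\nabla Y_i|\le C\bar g(\bar g+1)1_A$.

Both bounds are integrable. Summing (25) with $\phi=\phi_i$ therefore gives

$$\int\sum_i\phi_i\Lambda'(Y_i)\,\mathcal E=\int\sum_i\Xi_i\cdot\nabla\phi_i+\int\sum_i\phi_i\Lambda''(Y_i)J_i\cdot\nabla Y_i .\tag{26}$$

The first two integrands are dominated by the integrable functions $C|\mathcal E|$ and $C\bar g|u|/d$.

Let $t\to\infty$. At a.e. point of $Q_i$ where $u\ne0$, the function $\Lambda$ is eventually the identity near both $Y_i$ and $\mathcal B-G$. In case (a) this uses $Y_i,\mathcal B\ge\frac12|u|^2>0$. At such points we eventually have
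$$\Lambda'(Y_i)=1,\qquad\Lambda''(Y_i)=0,\qquad\Xi_i=0.$$
On $\{u=0\}$, the quantities $\mathcal E$, $J_i$ and $\Xi_i$ vanish a.e. Dominated convergence in (26) gives $\int_\Omega\mathcal E=0$. ∎

### Proof of Theorem 3

Hardy's inequality gives $u/d\in L^2$. For $u\in D_0^{1,2}(\Omega)$,

$$\int\mathbb S(\nabla u):\nabla u=\int\mu|\operatorname{curl}u|^2+\nu|\operatorname{div}u|^2\ge\min(\mu,\nu)\int|\nabla u|^2 .\tag{27}$$

It therefore suffices to show that the left side vanishes. Cases 1 and 2 follow directly from Theorem 2.

In case 3, $\rho u\in L^1$. Apply Theorem 2(b) with the potential $\max(-n,\min(G,n))$:
$$\int\mathbb S(\nabla u):\nabla u=\int_{\{|G|>n\}}\rho u\cdot\nabla G\longrightarrow0\qquad(n\to\infty).$$

In case 4, $\rho\nabla G\in L^{6/5}$. Hence $\rho\nabla G=\operatorname{div}T_0$ with $T_0=-\nabla\mathcal N(1_\Omega\rho\nabla G)\in L^2$. Theorem 2(a), with stress $\mathbb S(\nabla u)+T_0$ and zero force, gives
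$$\int\mathbb S(\nabla u):\nabla u=-\int T_0:\nabla u=\int\rho u\cdot\nabla G .$$
The last integral vanishes because $\rho u\in L^{q'}$ is divergence free and $G\in D_0^{1,q}$.

Finally, let $\Omega=\mathbb R^3$ and $G=0$. Steps 1–3 of Proposition 9 apply unchanged with $Q=Q^*=\mathbb R^3$, $a=0$ and all $r>0$. They give $p-\tilde p\in L^2(\mathbb R^3)$ and $\nabla b\in L^2(\mathbb R^3)$. Hence $b-b_\infty\in L^6$ for a constant $b_\infty\ge0$.

Define $\rho_\infty$ by $h(\rho_\infty^\gamma)=b_\infty^2$. Since $u$, $b-b_\infty$ and $p-\tilde p$ vanish at infinity, so does $\rho-\rho_\infty$. If $\rho_\infty=0$, case 1 gives $u=0$. Then $\nabla p=0$, so $\rho=0$. ∎

## 7. Proof of Theorem 4

Constants may now depend also on $\mu$ and $\lambda$. In this section $\Pi=\nu\operatorname{div}u$, so that $F=p-\nu\operatorname{div}u$ satisfies

$$\Delta F=\operatorname{div}(\rho f)-\operatorname{div}\operatorname{div}(\rho u\otimes u).\tag{28}$$

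Let $\psi\ge0$ be continuous, zero near $0$ and eventually constant. Put $\beta(z)=z\int_0^z\psi(t)t^{-2}\,dt$. Then (3) reads

$$\int\phi\,\psi(\rho)(p-F)=\nu\int\beta(\rho)u\cdot\nabla\phi\qquad(\phi\in C_c^\infty(\Omega)).\tag{29}$$

By dominated convergence, (29) remains valid when $\psi$ is multiplied by the indicator of $(z_0,\infty)$, with $z_0>0$.

For $\overline{B_r(x)}\subset\Omega$, let $E(x,r)$ be the value of
$$\|u\|_{H^1(B_1)}+\|\sigma\|_{L^1(B_1)}+\|f\|_{L^\infty(B_1)}$$
for the solution rescaled by (4).

**Lemma 10.** *For every $\epsilon\in(0,\alpha)$ there are $\varepsilon_0>0$ and $\vartheta\in(0,\frac1{16})$ such that*
$$E(x,r)\le\varepsilon_0\quad\Longrightarrow\quad E(x,\vartheta r)\le\vartheta^{\alpha-\epsilon}E(x,r).$$

*Proof.* Fix $\vartheta$, to be chosen below, and suppose that no $\varepsilon_0$ works. After rescaling, there are solutions with $0<\varepsilon_n=E_n(0,1)\to0$ and $E_n(0,\vartheta)>\vartheta^{\alpha-\epsilon}\varepsilon_n$. Put $v_n=u_n/\varepsilon_n$ and $q_n=p_n/\varepsilon_n$; the subscript $n$ is the sequence index. All constants below are independent of $\vartheta$ and of the sequence.

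By Lemma 6 and Hölder's inequality, with integrals and norms over $B_{1/2}$,

$$\int q_n|v_n|^2\le C,\qquad\|\rho_n|u_n|^2\|_{q_0}+\|\rho_nf_n\|_\gamma=o(\varepsilon_n),\qquad\int\rho_n(|u_n|^3+|f_n||u_n|)=o(\varepsilon_n^2).\tag{30}$$

By (28) and the Calderón–Zygmund estimate, $F_n/\varepsilon_n=F_n'+F_n''$, where $F_n''\to0$ in $L^1(B_{1/2})$ and $F_n'$ is harmonic there. Since $F_n/\varepsilon_n$ is bounded in $L^1$, we have $|F_n'|\le C_3$ on $B_{3/8}$ for large $n$.

Let $A\ge2C_3$, and let $\zeta$ be a cutoff for $B_{1/4}$ in $B_{3/8}$. Use (29) with $\phi=\zeta^2$ and $\psi=1_{(z_0,\infty)}$, where $z_0^\gamma=A\varepsilon_n$. Then
$$\beta(\rho_n)=(\rho_n/z_0-1)_+\le A^{-1}q_n1_{\{q_n>A\}},$$
and so
$$\frac12\int_{\{q_n>A\}}\zeta^2q_n\le\|F_n''\|_{L^1(B_{1/2})}+\frac CA\int_{\{q_n>A\}}\zeta q_n|v_n| .$$
By Cauchy–Schwarz and (30),
$$\int_{B_{1/4}\cap\{q_n>A\}}q_n\le CA^{-2}+A_n^{-2},$$
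where $A_n\to\infty$ does not depend on $A$. It follows that $q_n'=q_n1_{\{q_n\le A_n\}}$ is bounded in weak $L^3(B_{1/4})$, and that $q_n-q_n'\to0$ in $L^1(B_{1/4})$. By (30), also $\int_{B_{1/4}}(q_n-q_n')|v_n|\to0$.

Fix $m\in(2,3)$ with $\iota:=3/m-1<\epsilon$. Along a subsequence, $q_n'\rightharpoonup\bar q$ in $L^m(B_{1/4})$, and $v_n\to v$ weakly in $H^1$ and strongly in $L^2$. By (30), $\operatorname{div}\mathbb S(\nabla v)=\nabla\bar q$ in $B_{1/4}$. Interior estimates for the Lamé system give
$$\|v\|_{L^{3/\iota}(B_{1/8})}\le C\|v\|_{W^{1,m}(B_{1/8})}\le C .$$
Hölder's inequality now yields

$$\limsup\int_{B_{2\vartheta}}|v_n|^2\le C\vartheta^{3-2\iota},\qquad\limsup\int_{B_{2\vartheta}}q_n\le C\vartheta^{2-\iota},$$
$$\limsup\int_{B_{2\vartheta}}q_n|v_n|\le C\vartheta^{2-2\iota}.$$

Now let $\zeta$ be a cutoff for $B_\vartheta$ in $B_{2\vartheta}$. Test the energy equality (2) with $\zeta^2$, and apply (27) to $\zeta u_n$. This gives
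$$\int_{B_\vartheta}|\nabla u_n|^2\le C\int_{B_{2\vartheta}}\big(\vartheta^{-2}|u_n|^2+\vartheta^{-1}\sigma_n|u_n|+\rho_n|f_n||u_n|\big).$$
Hence $\limsup\int_{B_\vartheta}|\nabla v_n|^2\le C\vartheta^{1-2\iota}$.

Together with (30), these bounds give $\limsup E_n(0,\vartheta)/\varepsilon_n\le C\vartheta^{\alpha-\iota}$. Since $\iota<\epsilon$, this is a contradiction if $\vartheta$ was chosen small enough. ∎

**Lemma 11.** *If $\liminf_{r\to0}E(x_0,r)=0$, then there is a ball $U$ about $x_0$ such that $\rho\in L^\infty_{\rm loc}(U)$ and $u\in W^{1,m}_{\rm loc}(U)$ for all $m<\infty$.*

*Proof.* We have $E(x,r/2)\le CE(x_0,r)$ for $|x-x_0|<r/2$. Iterating Lemma 10 with $\epsilon=\alpha/2$ shows that $E(x,r)\to0$ uniformly on a ball $U$ about $x_0$. We can then iterate it with any $\epsilon\in(0,\alpha)$, and obtain $E(x,r)\le C_\epsilon r^{\alpha-\epsilon}$ on $U$ for small $r$. Thus
$$\|u_r\|_{L^\infty(U)}\le C_\epsilon r^{-\epsilon},\qquad\|u-u_r\|_{L^2(U)}\le Cr,$$
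with constants depending on the solution. By Chebyshev's inequality, $u\in L^m(U)$ for every finite $m$.

The rest is a bootstrap of the type used by Lions [17]. Suppose $p\in L^m_{\rm loc}(U)$ with $m\ge1$, and let $m<m_1<\min(\gamma m,m+1)$. By (28), $F\in L^{m_1}_{\rm loc}(U)$. Use (29) with $\phi\ge0$ and
$$\psi(z)=1_{\{z>1\}}\min(z,n)^{\gamma(m_1-1)}.$$
Choose $m_2$ with $\max(1/\gamma,m_1-1)<m_2<m$. Then $\beta(\rho)\le Cp^{m_2}$, so the right side of (29) is bounded independently of $n$. Young's inequality gives $\psi(\rho)|F|\le\frac12\psi(\rho)p+C|F|^{m_1}$. Letting $n\to\infty$, we get $p\in L^{m_1}_{\rm loc}(U)$.

By iteration, $p\in L^m_{\rm loc}(U)$ for all finite $m$. The Lamé estimates then give $u\in W^{1,m}_{\rm loc}(U)$. Since $\operatorname{div}(\rho u\otimes u)=\rho u\cdot\nabla u$, equation (28) gives $F\in W^{1,m}_{\rm loc}(U)$. In particular, $u$ and $F$ are locally bounded.

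By dominated convergence, (29) now holds for $\psi(z)=z^{\gamma m}$ and $\beta=\psi/(\gamma m-1)$, with $m\in\mathbb N$. Take $\phi=\zeta^{m+1}$, where $0\le\zeta\in C_c^\infty(U)$. Hölder's inequality gives
$$\|\zeta p\|_{m+1}\le\|\zeta F\|_{m+1}+\nu\,\frac{m+1}{\gamma m-1}\,\|u\cdot\nabla\zeta\|_{m+1}.$$
Letting $m\to\infty$ shows that $\zeta p$ is bounded. ∎

*End of the proof of Theorem 4.* Suppose that, at a point $x$,

$$r^{2\alpha-1}\int_{B_r(x)}|\nabla u|^2\to0\qquad(r\to0).\tag{31}$$

In the notation of Section 3, $\delta=o(r^{-\alpha})$ and $\tau+|\Pi_r(x)|=o(r^{-1-\alpha})$. Summing the inequality $|u_{r/2}(x)-u_r(x)|\le C\delta(x,r)$ over dyadic scales gives $V=o(r^{-\alpha})$. Since $2\alpha/\kappa=1+\alpha$, we get $\omega^{1/\kappa}=o(r^{-1-\alpha})$.

By (10) and Young's inequality,
$$p_r(x)\le2p_{2r}(x)+o(r^{-1-\alpha}).$$
So $y(r)=r^{1+\alpha}p_r(x)$ satisfies $y(r)\le2^{-\alpha}y(2r)+o(1)$, and therefore $y(r)\to0$. Thus $P=o(r^{-1-\alpha})$, and Lemma 7 gives $\langle\sigma\rangle_{B_r(x)}=o(r^{-1-\alpha})$. Also $\langle|u|^2\rangle_{B_r(x)}^{1/2}\le V+C\delta=o(r^{-\alpha})$. Hence $E(x,r)\to0$, and Lemma 11 applies at $x$.

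Let $S$ be the complement in $\Omega$ of the union of the balls given by Lemma 11. It is relatively closed, and (31) fails at each of its points. Note that $1-2\alpha=\frac{3-\gamma}{\gamma+1}$.

If $\gamma\ge3$, then (31) holds everywhere, so $S=\emptyset$. If $\gamma<3$, then (31) holds $\mathcal H^{1-2\alpha}$-almost everywhere, by the standard density theorem for the locally integrable function $|\nabla u|^2$. Hence $\mathcal H^{1-2\alpha}(S)=0$. ∎
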